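\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\tX}{\widetilde X}
\newcommand{\hX}{\widehat X_h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\fH}{\mathfrak H}
\newcommand{\bS}{\mathbf S}
\newcommand{\GW}{\mathrm{GW}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}

\title{Banana Manifolds of Every Dimension, with Applications to\\ Siegel Modular Forms and the Ceresa Cycle}
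\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The banana manifold $X_h$ is a small resolution of the $h$-fold fiber power of a generic rational elliptic surface. For $h=2$ it is Bryan's Calabi--Yau threefold, whose fiberwise Gromov--Witten potentials were expressed by Bryan and Pietromonaco through Siegel modular forms of genus two.

We prove that for every $h\ge2$, curve counting in the formal neighborhood of a singular fiber is governed by the universal theta divisor $\Theta\subset A$ over the Siegel space $\fH_h$. The small quantum connection is the Gauss--Manin connection on $H^h(A,\Theta)$. The genus one potential is an explicit multiple of the logarithm of the Andreotti--Mayer modular form, corrected by period determinants of $\Theta$. For $h\ge3$ all higher genera vanish. For the banana fourfold, the genus zero potential is the harmonic volume of the Ceresa cycle, and the genus one potential is $-\frac1{24}\log\chi_{18}$, where $\chi_{18}$ is Igusa's form of genus three. For the fivefold, the Schottky form appears.
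\end{abstract}

\section{Introduction}

Let $S\to\PP^1$ be a generic rational elliptic surface with a zero section, and fix $h\ge2$. The $h$-fold fiber power of $S$ is singular wherever two coordinates lie at a node. We define the \emph{banana manifold} of dimension $h+1$ as the normalized blow-up of all the antidiagonals,
\[
X_h=\mathrm{Bl}_{\{x_i+x_j=0\}_{i<j}}\big(S\times_{\PP^1}\cdots\times_{\PP^1}S\big).
\]
It is smooth and projective, with general fiber $E^h$ and twelve singular fibers. The formal neighborhood $\hX$ of one singular fiber is Calabi--Yau, and we call it the \emph{formal banana manifold}. A fiber class $\beta$ is recorded by its degrees against the divisors $\{x_i=x_j\}$, where $0\le i<j\le h$ and $x_0=0$. We track these degrees by variables $Q_{ij}$, which we regard as coordinates near a cusp of the Siegel space:
\begin{equation}\label{vars}
Q_{ij}=e^{2\pi\ii\tau_{ij}},\qquad m^T\Omega m=\sum_{i<j}\tau_{ij}(m_i-m_j)^2,\qquad m_0=0,\quad \Omega\in\fH_h .
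\end{equation}

The Donaldson--Thomas theory of $X_2$ in fiber classes was computed by Bryan \cite{Br}. Using the GW/DT correspondence, since proved by Pardon \cite{Pa}, Bryan and Pietromonaco \cite{Br,Pi1} deduced that the potentials of genus $g\ge2$ are meromorphic Siegel modular forms, and that the genus one potential is $-\frac12\log\chi_{10}$. Their argument uses the topological vertex and the Maass lift, both special to $h=2$. The thesis \cite{Pi1} suggests that the Siegel space appears because of mirror symmetry. \emph{Our goal is to derive automorphy from a mirror theorem, in every dimension.} The virtual dimension in genus $g$ is $(h-2)(1-g)$, so for $h\ge3$ only genus zero and genus one contribute.

The mirror is the theta divisor $\Theta=\{\theta=0\}$ in $A=\C^h/2\pi\ii(\Z^h+\Omega\Z^h)$, where
\[
\theta=\sum_{m\in\Z^h}c_mx^m,\qquad c_m=e^{\pi\ii m^T\Omega m},\qquad x^m=e^{m\cdot w},\qquad dw=dw_1\wedge\dots\wedge dw_h .
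\]

\begin{thm}\label{T0}
Near the cusp $Q=0$, the small quantum connection of $\hX$ converges. It is isomorphic to the Gauss--Manin connection on $H^h(A,\Theta)$, by an isomorphism taking the degree filtration to the Hodge filtration and the unit to $dw$.
\end{thm}

The genus one potential of $\hX$, including constant maps, is
\[
F_1=-\frac{(h-1)!}{24}\sum_{i<j}\log Q_{ij}+\sum_{\beta\ne0}\GW_{1,\beta}\,Q^\beta .
\]
Let $\cD_h$ be the Andreotti--Mayer form, the Siegel modular form of weight $(h+3)h!/2$ which vanishes where $\Theta$ is singular. From the \emph{primal cohomology} $K=\ker\big(H^{h-1}(\Theta)\to H^{h+1}(A)\big)$ we form the line bundle
\[
\cL=\bigotimes_q\big(\det K^{h-1-q,q}\big)^{\otimes q}.
\]
Near the cusp, the monodromy weight filtration gives $\cL$ a frame $\mathbf e$ normalized by periods. A \emph{modular frame} is a nowhere vanishing automorphic section of $\cL$. Both notions are made precise in Section \ref{sAM}.

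\begin{thm}\label{T1}
The bundle $\cL$ has a modular frame $\mathbf n$, unique up to scale. The series $F_1$ converges near the cusp, and up to an additive constant
\[
F_1=-\kappa_h\log\cD_h+\frac12\log\frac{\mathbf n}{\mathbf e},\qquad
\kappa_h=\begin{cases}(h-1)/48,& h\text{ odd},\\ (h+2)/48,& h\text{ even}.\end{cases}
\]
\end{thm}

We have $K=0$ for $h=2$, while for $h=3$ it has rank one and monodromy $\pm1$. Writing $\chi_5,\chi_{18},\chi_{68}$ for the products of the even theta constants, the first cases are
\[
F_1=\begin{cases}
-\frac1{12}\log\chi_5,&h=2,\\[2pt]
-\frac1{24}\log\chi_{18},&h=3,\\[2pt]
-\frac18\log(\chi_{68}J^2)-\frac12\log\det\Pi,&h=4.
\end{cases}
\]
Here $J$ is the Schottky form and $\Pi$ is a $5\times5$ matrix of periods of $K^{2,1}$. Twelve times the first line is the formula of \cite{Pi1}.

In genus zero, the fourfold has one period which is not a polynomial in $\Omega$. Let $V$ be the toric surface in the singular fiber of $\widehat X_3$ with normalization $\PP^1\times\PP^1$ whose rulings are tracked by $Q_{01}$ and $Q_{23}$.

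\begin{thm}\label{TC}
Let $h=3$ and let $\Omega$ be near the cusp, so that $A$ is the Jacobian of a plane quartic $C$. There is a $3$-chain $\Gamma$ in $A$, bounding the Ceresa cycle $\pm(C-C^-)$, with
\[
\frac1{(2\pi\ii)^3}\int_\Gamma dw=\tau_{01}\tau_{23}+\frac1{12}+\frac1{(2\pi\ii)^2}\sum_{\beta\neq0}\big\langle[V]\big\rangle_{0,\beta}\,Q^\beta .
\]
\end{thm}

These theorems concern $\hX$. The fiberwise invariants of the projective manifold $X_h$ are sums of twelve local contributions in genus zero. The same holds in genus one, unless $\beta$ is represented by a genus one curve in a smooth fiber (Lemma \ref{proper}). For those exceptional classes we do not prove the comparison.

\subsection{Outline of Topics}

Section 2 introduces the toric cover of $\hX$ and Givental's genus one formula \cite{Gi}. Divisors on $\hX$ have no lift to equivariant cohomology, so the formula does not directly give $dF_1$. We get around this by choosing the equivariant parameter according to the direction of differentiation.

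Section 3 treats the Hodge theory of $\Theta$, twisted by a holomorphic one-form. From stationary phase expansions we build a connection on a determinant line. This is in the spirit of Malgrange's description of isomonodromic tau functions \cite{Ma}. For curves it corresponds to the tau function of Kokotov and Korotkin \cite{KK}.

In Section 4 we prove Theorem \ref{T0}. The theta divisor was proposed as the mirror for $h=2$ by Hollowood, Iqbal and Vafa \cite{HIV}. Kanazawa and Lau \cite{KL} obtained the theta function as an SYZ mirror in all dimensions by counting disks, and we use their observation that translation symmetry makes the mirror map trivial. The description of quantum connections by twisted de Rham cohomology follows the toric case \cite{Gi,Ir,CCIT2}. Homological mirror symmetry for theta divisors is studied in \cite{HMS}.

Section 5 proves Theorem \ref{T1}. We show that our connection is modular and compute its residue at a nodal theta divisor. The result has the shape predicted by Bershadsky, Cecotti, Ooguri and Vafa \cite{BCOV} and established for Calabi--Yau hypersurfaces in \cite{Zi,EFM}. The form $\cD_h$ also occurs in Yoshikawa's formula \cite{Yo} for the analytic torsion of $\Theta$. We do not use analytic torsion.

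Section 6 proves Theorem \ref{TC}. The left side there is Harris's harmonic volume \cite{Ha}, and the term $\tau_{01}\tau_{23}$ is Zharkov's tropical Ceresa invariant \cite{Zh}. Regulator periods were related to local mirror symmetry by Doran and Kerr \cite{DK}.

Other sequels to \cite{Br,Pi1} treat quotient threefolds \cite{BP} and section classes \cite{Pi2}. Oberdieck \cite{Ob} conjectures that the family $E^h$ over the open moduli space of elliptic curves has Siegel quasimodular Gromov--Witten classes, and asks how much modularity survives at toroidal boundaries. We do not address his conjecture. Our theorems describe what the boundary fiber contributes to the theory of the total space.

\section{Introduction to the Formal Banana Manifolds}

\subsection{The Toric Cover}

Put $\Lambda=\Z^h$. The hyperplanes $m_i-m_j\in\Z$, $0\le i<j\le h$, cut $\mathbb R^h$ into unimodular simplices called \emph{alcoves}. Modulo $\Lambda$ there are $h!$ alcoves, and $(h-1)!$ walls in each direction $ij$. Let $\tX$ be the smooth toric variety, locally of finite type, whose fan is the cone over this triangulation placed at height one. It has a compact divisor $D_m$ for each $m\in\Lambda$, a fixed point for each alcove $\sigma$, and a function $t$ with divisor $\sum D_m$. Translation by $\Lambda$ commutes with the subtorus $T$ preserving $t$.

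Then $\hX$ is the quotient by $\Lambda$ of the completion of $\tX$ along $t=0$. Indeed, by Tate uniformization the fiber power of $S$ corresponds to the tiling by unit cubes. In a chart $ab=a'b'=t$ of two factors, the antidiagonal has ideal $(a-b',b-a')$, and $(a-b')/(b-a')=-a/a'$. Its blow-up therefore subdivides along $m_i-m_j\in\Z$.

For the full torus of $\tX$, equivariant classes are piecewise polynomials on the fan. The equivariant parameters are
\[
\lambda_0=\sum D_m,\qquad \lambda_i=\sum m_iD_m,\qquad\lambda=(\lambda_1,\dots,\lambda_h),
\]
and restriction to $T$ sets $\lambda_0=0$. The module $\mathsf H$ of compactly supported classes has as a basis the nonconstant monomials $D^a$ with $a$ supported on an alcove. Dividing it by the parameters gives $H_c^*(\tX)$.

A curve class on $\tX$ is a finitely supported vector $d=(d_m)$ with $\sum d_m=0$ and $\sum d_mm=0$. We set $Q^d=\prod c_m^{d_m}$. By \eqref{vars} this equals $Q_{ij}$ for a wall in direction $ij$. For a symmetric matrix $\xi$, define
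\[
D_\xi=\tfrac12\sum_m(m^T\xi m)D_m,\qquad \partial_\xi(2\pi\ii\Omega)=\xi,\qquad\text{so that}\quad\partial_\xi Q^d=(D_\xi\cdot d)\,Q^d .
\]
Translation by $n$ changes $D_\xi$ by a combination of $n^T\xi\lambda$ and $\lambda_0$. Thus $D_\xi$ is periodic when $\lambda_0=0$ and $\xi\lambda=0$.

\subsection{The Gromov--Witten Invariants}

Rational curves in fibers of $X_h$ lie in the singular fibers and lift to $\tX$. The genus zero invariants of $\hX$ are therefore those of $\tX$, summed over classes $d$ modulo $\Lambda$, with insertions in $H^*(\tX)^\Lambda$. The \emph{small quantum connection} of $\hX$ is $\partial_\xi+D_\xi\star$ on this space. We also use the equivariant operator
\[
(\bS\gamma)_\sigma=\gamma_\sigma+\sum_{d\ne0}Q^d\Big\langle\gamma,\frac{[\sigma]}{z-\psi}\Big\rangle_{0,d}
\]
on functions of alcoves. Each of its $Q$-coefficients relates only alcoves at bounded distance. It satisfies the quantum differential equation
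\begin{equation}\label{qde}
(z\partial_\xi+D_\xi)\,\bS=\bS\,(z\partial_\xi+D_\xi\star).
\end{equation}

Genus one curves need not lift. Since $h\ge2$, the weights of $T$ at each fixed point are pairwise independent. We define $\GW_{1,\beta}$ as the usual sum over graphs in the virtual localization formula for $T$ acting on $\hX$.

\begin{lem}\label{proper}
The invariant $\GW_{1,\beta}$ is a rational number independent of $\lambda$. If no genus one curve in a smooth fiber of $X_h$ has class $\beta$, then $\GW_{1,\beta}(X_h)=12\,\GW_{1,\beta}$.
\end{lem}

\begin{proof}
Twist the action of $\Lambda$ by a homomorphism $c:\Lambda\to T$. This does not change the sum over graphs. Take $c=\exp(\xi^{-1}Z)$, where $m^T\xi m=2\sum(m_i-m_j)^2$ and $Z$ is symmetric. Then the ample divisor $D_\xi$ descends, and by Mumford's construction \cite{Mu1} the quotient algebraizes to a projective scheme over $\C[[t]]$ with generic fiber $T/\{t^mc(m)\}$. An endomorphism of the geometric generic fiber is an integer matrix commuting with $c$. For very general $Z$ it is a scalar, so this fiber contains no elliptic curve.

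The proper stack of genus one stable maps of bounded degree is then annihilated by a power of $t$. The torus $T$ acts on every thickening of the central fiber, hence on this stack and its obstruction theory. By virtual localization \cite{CKL}, the sum over graphs is the degree of the virtual class, which has dimension zero. The same reasoning with $c=1$ proves the second statement.
\end{proof}

\subsection{Givental's Formula}

Let $\lambda_0=0$, and call $\lambda$ \emph{generic} if it lies on no rational hyperplane. Write $e_\sigma=\prod_{v\in\sigma}D_v|_\sigma$. On periodic functions $\gamma$, the expansion of $\bS$ at $z=0$ has the form
\begin{equation}\label{SR}
e_\sigma^{-1/2}\Big(1-\frac z{12}\sum_{v\in\sigma}\frac1{D_v|_\sigma}\Big)(\bS\gamma)_\sigma
=e^{\tilde u_\sigma/z}\Big(\big(1+zR+O(z^2)\big)\Psi\gamma\Big)_\sigma .
\end{equation}
Here $R$ and $\Psi$ are $h!\times h!$ matrices over $\C[[Q]]$, and $\tilde u_\sigma$ vanishes at $Q=0$. Put $\Delta_\sigma=(\Psi1)_\sigma^{-2}$.

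\begin{prop}\label{giv}
If $\lambda$ is generic and $\xi\lambda=0$, then
\[
\partial_\xi F_1=\sum_{\sigma\bmod\Lambda}\Big(\frac1{48}\partial_\xi\log\Delta_\sigma+\frac12R_{\sigma\sigma}\big(D_\xi|_\sigma+\partial_\xi\tilde u_\sigma\big)\Big).
\]
\end{prop}

\begin{proof}
Givental \cite[\S\S2--3]{Gi} proves \eqref{SR}, and shows that the right side is the genus one correlator of the insertion $D_\xi$. He states this for compact targets, but the proof is a resummation of fixed point graphs. Graphs with a genus one vertex give the term with $\Delta_\sigma$ and the term with $\frac1{12}$ in \eqref{SR}. Graphs with a cycle give the rest of $R_{\sigma\sigma}$. The only inputs are the graph contributions and the genus zero string and WDVV equations, which hold on $\tX$. So the formula holds on $\hX$ for any periodic insertion, and $D_\xi$ is periodic.

Adding a marked point at a vertex multiplies its contribution by $\sum_ed_e/w_e$, where $d_e$ and $w_e$ are the degrees and weights of the adjacent edges. Hence the divisor equation for $D_\xi$ holds graph by graph. Finally, the constant term on the right is $-\frac1{24}$ times the total degree of $D_\xi$ on the walls modulo $\Lambda$, in agreement with the definition of $F_1$.
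\end{proof}

\section{Theta Divisors and Their Twisted Periods}

\subsection{The Andreotti--Mayer Form and the Primal Cohomology}\label{sAM}

Let $\fH^\circ\subset\fH_h$ be the locus where $\Theta$ is smooth. We use the following facts about its complement $\mathcal N_0$; see \cite{Mu2,De,Yo} and the summary in \cite{GIMS}. It is a divisor. Modulo $Sp_{2h}(\Z)$ it consists of the theta-null component and, for $h\ge4$, one further component. The general $\Theta$ has exactly one singular point on the first and exactly two on the second, and these points are nodes. The form $\cD_h$ is the product of the even theta constants and the square of a reduced equation of the second component. So its order of vanishing is the number of nodes.

\begin{defn}
A \emph{modular frame} of $\cL$ is a multivalued, nowhere vanishing holomorphic section over $\fH^\circ$ with two properties. Some power of it is single valued and transforms under $Sp_{2h}(\Z)$ with a weight. At a general point of each component of $\mathcal N_0$, after a double cover making the monodromy unipotent, it generates the canonical extension of $\cL$.
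\end{defn}

A power of the ratio of two modular frames is a nowhere vanishing Siegel modular form. By the Koecher principle it is constant, so a modular frame is unique up to scale.

\begin{lem}\label{tate}
Near the cusp $\Theta$ is smooth, and the limit mixed Hodge structure of $K$ along the curve $Q_{ij}=q$ is of Hodge--Tate type.
\end{lem}

\begin{proof}
In Mumford's toroidal model, $A$ degenerates at $Q=0$ to a union of copies of $\PP^h$, one for each alcove $\sigma$ modulo $\Lambda$. On this copy $\theta$ becomes the linear form $\sum_{v\in\sigma}c_vx^v$. So $\Theta$ is transverse to all strata, which gives smoothness. After toroidal semistable reduction, the open strata of the limit of $\Theta$ are products of tori and complements of hyperplane arrangements. The closed strata then have Hodge--Tate cohomology, and the weight spectral sequence gives the claim.
\end{proof}

The monodromy weight filtration on $K$ is therefore opposite to the Hodge filtration. Flat sections of its graded pieces trivialize each $K^{p,q}$. This defines the frame $\mathbf e$ of $\cL$, up to scale.

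\subsection{Twisted Cohomology}

Let $\Theta$ be smooth and $Y=A\setminus\Theta$. We identify a nonzero $\lambda\in\C^h$ with the one-form $\sum\lambda_i\,dw_i$. Since $Y$ is affine, $H^j(Y)=0$ for $j>h$. The Gysin sequence and the Lefschetz theorems give $H^j(Y)=H^j(A)/[\Theta]H^{j-2}(A)$ for $j<h$, and
\begin{equation}\label{gysin}
0\longrightarrow H^h(A)/[\Theta]H^{h-2}(A)\longrightarrow H^h(Y)\longrightarrow K(-1)\longrightarrow0 .
\end{equation}
We write $P_k=F^{h+1-k}$ for the Hodge filtration on $H^h(Y)$ and on
\[
\cH_\lambda=H^h(Y)/\lambda\wedge H^{h-1}(Y).
\]
Consider the complex of sheaves
\[
\cB^p=\bigoplus_{k\ge1}z^k\,\Omega_A^p(k\Theta),\qquad\text{with differential } zd-\lambda\wedge .
\]
We give the summand $z^k\Omega_A^p(k\Theta)$ \emph{level} $k+h-p$. Let $\cE_\lambda$ be the hypercohomology in degree $h$, filtered by level. The sheaves $\cB^p$ are acyclic, so $\cE_\lambda$ is a quotient of $H^0(\cB^h)$.

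\begin{lem}\label{frames}
The space $\cH_\lambda$ has dimension $h!$. The complex $\cB^\bullet$ has hypercohomology only in degree $h$, and $\gr\cE_\lambda=\bigoplus_kz^kP_k\cH_\lambda$.
\end{lem}

\begin{proof}
We first show that $(H^\bullet(Y),\lambda\wedge)$ is exact in degrees $j<h$. Suppose $\lambda\alpha=[\Theta]\alpha'$ in $H^*(A)$, with $\alpha$ of degree $j$. Then $[\Theta]\lambda\alpha'=0$, so $\lambda\alpha'=0$ by hard Lefschetz. Hence $\alpha'=\lambda\alpha''$, and $\alpha-[\Theta]\alpha''$ is divisible by $\lambda$. The argument respects Hodge types. In particular $\dim\cH_\lambda=(-1)^he(Y)=h!$.

The operator $zd$ preserves level and $\lambda\wedge$ lowers it by one. By Deligne's comparison of the pole order and Hodge filtrations \cite[3.1.11]{Del}, the level $k$ part of $(\cB^\bullet,zd)$ is quasi-isomorphic to $\Omega^{\ge h+1-k}(\log\Theta)$. Its hypercohomology is $F^{h+1-k}H^*(Y)$. In the spectral sequence of the level filtration, the next differential is $-\lambda\wedge$, and what remains is concentrated in degree $h$.
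\end{proof}

Choose a basis of $\cH_\lambda$ compatible with $P_\bullet$, and lift it to elements $b_a\in\cE_\lambda$ of the corresponding levels $k_a$. We call $b=(b_a)$ an \emph{adapted frame}. By the lemma, every element of level at most $k$ is uniquely $\sum g_a(z)b_a$ with $\deg g_a\le k-k_a$. An adapted frame determines a frame $\mathbf b$ of
\begin{equation}\label{line}
\bigotimes_k(\det\gr_k\cH_\lambda)^{\otimes(k-1)}=\cL\otimes\cA_\lambda .
\end{equation}
The line $\cA_\lambda$ comes from the left term of \eqref{gysin}. It depends functorially on the vector space $H^{1,0}(A)$ and its vector $\lambda$. The basis $dw_i$ therefore gives it a frame $\mathbf a$ which is constant in $\Omega$.

\subsection{Stationary Phase}

Call $\lambda$ \emph{regular} if $\lambda|_\Theta$ has nondegenerate zeros. There are then $h!$ zeros $p$, and they correspond to the critical points of
\[
W=\rho\,\theta(w)-\lambda\cdot w,\qquad\rho\in\C^* .
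\]
Let $u_p$ be the critical value and $\Delta_p$ the Hessian determinant in the coordinates $(\log\rho,w)$. For a local section $b=(k-1)!(-z)^kf\,dw/\theta^k$ of $\cB^h$, define $\Phi_p(b)\in\C[[z]]$ by the formal Gaussian integral
\[
\int_p\rho^kf\,e^{W/z}\,\frac{d\rho}\rho\,dw=(-2\pi z)^{(h+1)/2}\,e^{u_p/z}\,\Phi_p(b).
\]
Rescaling $\rho$ shows that any local equation of $\Theta$ may replace $\theta$. Integration by parts shows that $\Phi_p$ is $\C[z]$-linear and vanishes on the image of $zd-\lambda\wedge$. An adapted frame thus gives a square matrix
\[
\Phi=\big(\Phi_p(b_a)\big)=\big(1+zR+O(z^2)\big)\Psi .
\]
Modulo $z$, the complex $\cB^\bullet$ is quasi-isomorphic to the Koszul complex of the section $\lambda$ of $\Omega^1(\log\Theta)$. This section has simple zeros at the points $p$, so $\Psi$ is invertible.

For $\phi$ a combination of the functions $x^n/\theta^k$, put $\mathrm P\phi=\sum_m\phi(w+2\pi\ii\Omega m)$. These series span $H^0(\mathcal O(k\Theta))$. The sum of the translates of $\phi\,dw$ is a form on the total space of the family. Differentiating it shows that $\mathrm P(\partial_\xi\phi)\,dw$ represents the Gauss--Manin derivative $\nabla_\xi$ of $\mathrm P\phi\,dw$. It has a pole of order at most $k+1$. It differs from $\partial_\xi(\mathrm P\phi)\,dw$ by a term of the form $\sum\xi_{ij}\partial_i\phi_j\,dw$, which $\Phi_p$ kills when $\xi\lambda=0$. So for fixed $\lambda$ and $\xi\lambda=0$, with $U=\mathrm{diag}(u_p)$,
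\begin{equation}\label{ode}
(z\partial_\xi+\partial_\xi U)\Phi=\Phi N,\qquad N=C+zE+\cdots,\qquad\deg_zN_{a'a}\le k_a+1-k_{a'} .
\end{equation}
The coefficients of maximal allowed degree form the Gauss--Manin matrix of $\cH_\lambda$. The first two orders of \eqref{ode} give
\begin{equation}\label{first}
C=\Psi^{-1}(\partial_\xi U)\Psi,\qquad\tr E=\partial_\xi\log\det\Psi .
\end{equation}

\begin{defn}
Let $\mu=\mathrm{diag}(k_a-1)$. For regular $\lambda$ and $\xi\lambda=0$, set
\[
\eta_b(\xi)=\tr(R\,\partial_\xi U)-\tr(\mu E)+\frac1{24}\sum_p\partial_\xi\log\Delta_p .
\]
\end{defn}

\begin{lem}\label{gauge}
For two adapted frames, $\eta_{b'}(\xi)=\eta_b(\xi)-\partial_\xi\log(\mathbf b'/\mathbf b)$.
\end{lem}

\begin{proof}
Write $b'=bG$, where $\deg G_{a'a}\le k_a-k_{a'}$. It suffices to treat two cases.

If $G$ is independent of $z$, then $R'=R$ and $E'=G^{-1}EG+G^{-1}\partial_\xi G$. Both $G$ and $E$ are block triangular, so $\tr(\mu E)$ increases by $\partial_\xi\log(\mathbf b'/\mathbf b)$.

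If $G=1+zB+\cdots$, then $\mathbf b'=\mathbf b$, $R'=R+\Psi B\Psi^{-1}$ and $E'=E+[C,B]$. So $\eta$ changes by $\tr(CB)-\tr([\mu,C]B)$. A product $C_{a'a}B_{aa'}$ is nonzero only if $k_{a'}-k_a=1$, so the change is zero.
\end{proof}

\section{The Mirror Theorem}

We now compare the two preceding sections. The idea is to apply the toric mirror theorem on large finite pieces of $\tX$ and then sum over $\Lambda$.

\subsection{The Mirror Isomorphism on the Cover}

Put $y_m=\rho c_mx^m$, so that $\rho\theta=\sum y_m$. For a monomial $y^a$ define
\begin{equation}\label{Ifun}
I(y^a)=\sum_dQ^d\prod_m\frac{\prod_{j\le0}(D_m+jz)}{\prod_{j\le d_m-a_m}(D_m+jz)} .
\end{equation}
This respects the relations $y^a=Q^{a-a'}y^{a'}$. At an alcove $\sigma$, only terms with $d_m\ge a_m$ for all $m\notin\sigma$ survive. For these, $Q^d=\prod_{m\notin\sigma}\hat c_m^{\,d_m}$, where $\log\hat c_m$ is $\log c_m$ minus its affine interpolation from $\sigma$. By \eqref{vars}, $\hat c_m$ is a monomial in the $Q_{ij}$ of positive degree, and the degree grows quadratically with the distance from $\sigma$. So $I(y^a)|_\sigma$ is a power series in $Q$.

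The $d$-th term of $I(y_my^a)+a_mzI(y^a)$ is $D_m+d_mz$ times that of $I(y^a)$. Summing over $m$, we see that $I$ intertwines the following operators:
\begin{equation}\label{inter}
z\rho\partial_\rho+\rho\theta\leftrightarrow\lambda_0,\qquad
z\partial_i+\rho\,\partial_i\theta\leftrightarrow\lambda_i,\qquad
z\partial_\xi+\rho\,\partial_\xi\theta\leftrightarrow z\partial_\xi+D_\xi .
\end{equation}
Let $\mathsf R$ be the $\C[z,Q]$-span of the nonconstant monomials $y^a$, completed $Q$-adically in each degree. Here $\deg y_m=\deg z=1$. The monomials supported on an alcove form a topological basis.

\begin{prop}\label{M}
There is a series $g\in\C[[Q]]$ such that $M=\bS^{-1}e^{-g\lambda_0/z}I$ satisfies $M(1)=1$ and is a graded, $\Lambda$-equivariant isomorphism $\mathsf R\to\mathsf H[z][[Q]]$.
\end{prop}

\begin{proof}
Restricting the triangulation to a cube $[-L,L]^h$ gives a smooth semi-projective toric Calabi--Yau manifold. On it, the mirror theorem \cite{CCIT1} says $I(1)=\bS_\tau1$. Here $\tau=\sum g_mD_m$ is the coefficient of $1/z$ in $I(1)$, and $\bS_\tau$ is $e^{\tau/z}\bS$ with $Q^d$ replaced by $Q^de^{\tau\cdot d}$. Before the Novikov variables are specialized, $I(y^a)$ is obtained from $I(1)$ by the operators $D_m+d_mz-jz$, which are logarithmic derivatives. By the quantum differential equation, $\bS_\tau^{-1}I(y^a)$ is an equivariant class, polynomial in $z$ and homogeneous of degree $|a|$.

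Now work modulo a fixed power of $Q$. The series $g_m$ is a sum over the classes $d$ with only $d_m$ negative. For $m$ far from the boundary it equals one series $g$, by translation invariance. There we have $\tau=g\lambda_0$ and $\tau\cdot d=0$. Hence, far from the boundary, $M(y^a)$ agrees with the class just constructed. Letting $L$ grow shows that $M(y^a)$ is piecewise polynomial. For $a\ne0$ it has bounded support, since $I(y^a)$ does.

Finally, if $a$ is supported on an alcove, then $M(y^a)=\prod_m\prod_{0\le j<a_m}(D_m-jz)$ at $Q=0$. So $M$ is an isomorphism.
\end{proof}

For $k=|a|\ge1$, define
\[
[y^a]=(k-1)!(-z)^k\,\mathrm P\big(y^a/(\rho\theta)^k\big)\,dw\ \in H^0(\cB^h).
\]

\begin{proof}[Proof of Theorem \ref{T0}]
Take $\Lambda$-coinvariants in Proposition \ref{M} and divide by $\lambda_0,\dots,\lambda_h$. The target becomes $H_c^*(\tX)_\Lambda[z][[Q]]$. In the source, the orbit sums of the basis monomials of degree $k$ form a basis of the theta functions of order $k$. Under $y^a\mapsto[y^a]$, the first operator in \eqref{inter} gives the relation $\theta f/\theta^{k+1}=f/\theta^k$. The second becomes $z\partial_i$ and the third becomes $z\nabla_\xi$. So the source becomes the completion at $Q=0$ of
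\[
H^0(\cB^h)/zd\,H^0(\cB^{h-1})=\bigoplus_kz^kP_kH^h(Y),
\]
presented in each degree by finitely many generators and relations with convergent coefficients. Set $z=1$. By \eqref{qde}, $M$ is a formal filtered isomorphism
\begin{equation}\label{dualiso}
\big(H^h(Y),\nabla_\xi\big)\cong\big(H_c^*(\tX)_\Lambda,\ \partial_\xi+D_\xi\star\big).
\end{equation}
The map $I=\bS M$ is a formal isomorphism between the convergent logarithmic connections $\nabla_\xi$ and $\partial_\xi+D_\xi\cup$, so it converges. The factor $M$ preserves the filtration and $\bS-1$ raises degree. By Gaussian elimination both factors converge, and hence so does $D_\xi\star$. Dualizing \eqref{dualiso} and multiplying by $(-1)^j$ on $H^{2j}$ gives the isomorphism of the theorem.

It remains to locate $dw$. By \eqref{inter}, $\sum_mM(y_m)=\lambda_0=\sum_mD_m$. So \eqref{dualiso} sends $-dw|_Y$ to $[D_0]$. For invariant classes $\gamma,\gamma'$ and $d\ne0$, the sum of $\langle\gamma D_0,\gamma'\rangle_{0,d}$ over the translates of $d$ vanishes, because $\sum D_m=0$ in $H^2(\tX)$. Thus there are no quantum corrections in
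\begin{equation}\label{abel}
M\big(\nabla_{\xi_1}\cdots\nabla_{\xi_j}dw|_Y\big)=-D_{\xi_1}\cdots D_{\xi_j}[D_0].
\end{equation}
The classes $dw\in H^h(A,\Theta)$ and $1$ both span $F^h$. For $D_\xi$ ample, their pairings with $\nabla_\xi^hdw|_Y$ and with $D_\xi^h[D_0]$ respectively are nonzero constants. So they correspond up to a constant, which we scale away.
\end{proof}

\begin{lem}\label{cuspframe}
Under \eqref{dualiso}, the graded subspace $\gr(\lambda\wedge H^{h-1}(Y))$ is constant. The resulting constant frame of \eqref{line} is $\mathbf e\otimes\mathbf a$, up to scale.
\end{lem}

\begin{proof}
The derivatives of $dw$ span the left term of \eqref{gysin}. Their symbols are constant in the basis $dw_i$, and by \eqref{abel} they are constant on the other side. This proves the first claim and accounts for $\mathbf a$.

It also shows that $K$ inherits a graded frame of its canonical extension at the cusp, in which the connection matrix raises degree by exactly one. By Lemma \ref{tate}, the residue along $Q_{ij}=q$ satisfies hard Lefschetz for this grading. So the flat filtration by degree $\ge k$ is the monodromy weight filtration, and the induced frame of $\cL$ is $\mathbf e$.
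\end{proof}

\subsection{The Genus One Potential near the Cusp}

\begin{prop}\label{cusp}
Let $\lambda$ be generic and $\xi\lambda=0$. Near the cusp $\lambda$ is regular, the series $\partial_\xi F_1$ converges, and for every adapted frame
\[
2\,\partial_\xi F_1=\eta_b(\xi)+\partial_\xi\log\frac{\mathbf b}{\mathbf e\otimes\mathbf a}.
\]
\end{prop}

\begin{proof}
In the coordinates $y_v$, $v\in\sigma$, we have
\[
W=\sum_{v\in\sigma}\big(y_v-D_v|_\sigma\log(y_v/c_v)\big)+\sum_{m\notin\sigma}y_m ,
\]
and each $y_m$ in the last sum is $\hat c_m$ times a Laurent monomial. At $Q=0$ there is a nondegenerate critical point $y_v=D_v|_\sigma$. It deforms analytically to a critical point $p_\sigma$.

Formal Gaussian integrals commute with expansion in $Q$. So we may expand $\exp(\sum_{m\notin\sigma}y_m/z)$ and integrate each monomial as a product of Gamma integrals. Inserting $y_v^n$ multiplies the $v$-th integral by $\prod_{j\le0}(D_v+jz)/\prod_{j\le-n}(D_v+jz)$, restricted to $\sigma$. Comparing with \eqref{Ifun} and using Stirling's series, we get
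\[
e^{\tilde u_\sigma/z}\,\Phi_{p_\sigma}([y^a])=e_\sigma^{-1/2}\Big(1-\frac z{12}\sum_{v\in\sigma}\frac1{D_v|_\sigma}+\cdots\Big)(\bS\gamma)_\sigma .
\]
Here $\gamma$ is the sum of the translates of $M(y^a)$, the omitted terms are independent of $Q$, and $\partial_\xi u_{p_\sigma}=D_\xi|_\sigma+\partial_\xi\tilde u_\sigma$. The functions $\gamma$ span all periodic functions. So the $h!$ points $p_\sigma$ are distinct in $A$, and $\lambda$ is regular.

By Lemma \ref{cuspframe}, we can choose $h!$ monomials $D^a$ which give a basis of $\gr\cH_\lambda$. For small $Q$, the elements $b_a=[y^a]$ form an adapted frame. The elements $b'_a=[M^{-1}D^a]$ form a second one, defined over the fraction field of $\C[[Q]]$, and $\mathbf b'=\mathbf e\otimes\mathbf a$ up to scale.

In the frame $b'$, the matrix $\Phi$ is that of \eqref{SR} in a constant basis, so the two matrices called $R$ agree. The same computation for $y^a=1$ shows $\Delta_{p_\sigma}=\Delta_\sigma$. By \eqref{qde} we have $N=D_\xi\star$ in this frame, so $E=0$. Proposition \ref{giv} now reads $2\partial_\xi F_1=\eta_{b'}(\xi)$. Lemma \ref{gauge} is purely algebraic, so it applies to $b$ and $b'$ and gives the formula. Its right side converges.
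\end{proof}

\section{The Automorphy of the Genus One Potential}

We study the section $\mathbf s=e^{2F_1}\mathbf e$ of $\cL$. First we continue it to $\fH^\circ$, and then we find its singularity along $\mathcal N_0$.

\subsection{Analytic Continuation and Modularity}

\begin{prop}\label{cont}
There is a flat holomorphic connection on $\cL$ over $\fH^\circ$ for which $\mathbf s$ is horizontal. For regular $\lambda$, $\xi\lambda=0$ and any adapted frame,
\begin{equation}\label{conn}
\partial_\xi\log\frac{\mathbf s\otimes\mathbf a}{\mathbf b}=\eta_b(\xi).
\end{equation}
There is a rational number $\nu$ such that each $\gamma\in Sp_{2h}(\Z)$ takes $\mathbf s$ to a constant multiple of $j(\gamma,\Omega)^\nu\,\mathbf s$, where $j$ is the usual determinant factor of automorphy.
\end{prop}

\begin{proof}
By Lemma \ref{gauge}, equation \eqref{conn} defines a covariant derivative on $\cL$ in the direction $\xi$, depending holomorphically on $(\Omega,\lambda,\xi)$. Since $h\ge2$, we can choose pairs $(\lambda^j,\xi^j)$, $j\ge1$, with $\lambda^j$ generic and $\xi^j\lambda^j=0$, such that the $\xi^j$ are a basis of the symmetric matrices. Proposition \ref{cusp} then shows that $F_1$ converges.

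Take one more pair $(\lambda^0,\xi^0)$ and write $\xi^0=\sum\alpha_j\xi^j$. Near the cusp, the covariant derivatives satisfy the same linear relation, because they all annihilate $\mathbf s$, which is independent of $\lambda$ by Lemma \ref{proper}. The space of all such data, with $\Omega\in\fH^\circ$ and every $\lambda^j$ regular, is connected. So the relation holds everywhere, and we obtain one connection. It is flat near the cusp, hence everywhere.

The conditions that $\lambda$ is fixed and $\xi\lambda=0$ say that the periods of $\lambda$ are constant. They are therefore invariant under $Sp_{2h}(\Z)$. A modular transformation identifies the pairs $(A,\Theta)$ after translation by a half period, which does not change $\partial_\xi u_p$. So the first two terms of $\eta_b$ are invariant. Each $\Delta_p$ is multiplied by a fixed power of $j(\gamma,\Omega)$, as the volume form changes.

Finally, along such a direction the change of basis of $H^{1,0}(A)$ varies in a coset of the stabilizer of $\lambda$ in $GL_h$. Every algebraic character of this stabilizer is a power of the determinant. So $\mathbf a$ also changes by a fixed power of $j(\gamma,\Omega)$, up to a factor killed by $\partial_\xi$.
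\end{proof}

\subsection{The Residue at a Nodal Theta Divisor}

Let $\Omega_0$ be a general point of a component of $\mathcal N_0$, and let $r$ be the number of nodes. Choose $\lambda$ general. Then its zeros on the smooth locus of $\Theta$ are nondegenerate, and the Hessian of $\theta$ at each node is nondegenerate on $\ker\lambda$. By the heat equation, $\partial_\xi\theta=\frac12\sum\xi_{ij}\partial_i\partial_j\theta$. So we can choose $\xi$ with $\xi\lambda=0$ and $\partial_\xi\theta\ne0$ at the nodes. We work over the disc $\Omega=\Omega_0+s^2\xi$, and use \eqref{ode} and $\eta_b$ with the vector field $s\partial_s$.

\begin{prop}\label{residue}
Over this disc, $\mathbf s$ is $s^{-4r\kappa_h}$ times a generator of the canonical extension of $\cL$.
\end{prop}

\begin{proof}
\emph{Step 1: an adapted frame over the disc.} Blow up the nodes in the total space of the family $A$. The central fiber is reduced, and together with the strict transform of $\Theta$ it has normal crossings. Define $\cB^\bullet$ using relative forms with logarithmic poles along the central fiber.

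By Steenbrink and Zucker \cite[\S5]{SZ}, the direct images of the truncated logarithmic de Rham complexes are free, and they give the Hodge filtration on the canonical extension of $H^*(Y)$. The sequence \eqref{gysin} extends to a strict exact sequence of filtered bundles. The proof of Lemma \ref{frames} therefore applies over the whole disc. We obtain a free module $\overline\cE$ with an adapted frame $b$, such that $\mathbf b/\mathbf a$ generates the canonical extension of $\cL$. By \eqref{conn}, we must show that $\eta_b(s\partial_s)$ is holomorphic at $s=0$ with value $-4r\kappa_h$.

The trace of $E$ is the trace of the Gauss--Manin matrix of $\cH_\lambda$, which is nilpotent at $s=0$. By \eqref{first}, $\det\Psi$ is therefore a unit at $s=0$.

\emph{Step 2: a local model.} By the Morse lemma with parameters and Weierstrass preparation, near a node there are coordinates $(v,y)$ in which $\Theta$ has equation
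\[
f=v_1^2+\dots+v_{h-1}^2+y^2-\tilde s^{\,2},\qquad\text{and}\qquad\lambda\cdot w=y+y_0(s^2),
\]
where $\tilde s/s$ is a unit. Neither $y_0$ nor this unit affects the values at $s=0$ below, so we suppress them. Put $\omega_j=(j-1)!(-z)^j\,dv\,dy/f^j$. After the Gaussian integration in $v$ and $y$, the integral defining $\Phi(\omega_j)$ is a multiple, independent of $s$ and $j$, of
\[
\int\rho^{\,j-h/2}\exp\Big(-\frac1z\Big(s^2\rho+\frac1{4\rho}\Big)\Big)\frac{d\rho}\rho .
\]
There are two critical points, $\rho=\mp1/2s$, with critical values $u=\pm s$. Their Hessians are units times $s^{1-h}$. We use the following pairs of forms, with matrix $N'$ as in \eqref{ode}:
\[
h=2j:\ \ (\omega_j,\,-2s^2\omega_{j+1}),\ \ N'=\begin{pmatrix}0&s^2\\1&0\end{pmatrix};\qquad
h=2j+1:\ \ (\omega_j,\,-2s\,\omega_{j+1}),\ \ N'=\begin{pmatrix}0&s\\s&0\end{pmatrix}.
\]
For odd $h$ the integrals are pure exponentials, and $R'=0$. For even $h$ they are the Bessel expansions
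\[
u^{-1/2}e^{u/z}\Big(1+\frac z{8u}+\cdots\Big),\qquad u^{1/2}e^{u/z}\Big(1-\frac{3z}{8u}+\cdots\Big),
\]
so the diagonal entries of $R'$ are $-1/8u$. At each critical point away from the nodes we use the local form $z\,dw/\theta$. There $\Phi'$ is holomorphic and invertible at $s=0$, so $N'$ vanishes at $s=0$.

Altogether, $\det\Psi'$ is a unit. At $s=0$ the matrix $N'$ is independent of $z$ and has square zero. Moreover, at $s=0$,
\begin{equation}\label{model}
\tr(R's\partial_sU)+\frac1{24}\sum_ps\partial_s\log\Delta_p
=-\frac{r(h-1)}{12}-\begin{cases}0,&h\text{ odd}\\ r/4,&h\text{ even}\end{cases}\ =\,-4r\kappa_h .
\end{equation}

\emph{Step 3: comparison.} The model forms are homogeneous of nonnegative degree in $(v,y,s)$. So they are sections of $\cB^h$ near the exceptional divisors. For any $n$, the complex $\cB^\bullet/z^n$ is exact away from the exceptional divisors and the other critical points, since modulo $z$ it is the Koszul complex of $\lambda$. Its hypercohomology is thus a direct sum over neighborhoods of these sets. Hence the local forms of Step 2 define elements $b'=bG$ of $\overline\cE/z^n$, with $G$ holomorphic in $s$ and $\Phi'\equiv\Phi G$.

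Both $\det\Psi$ and $\det\Psi'$ are units, so $G$ is invertible. It follows that $N$ is holomorphic at $s=0$, and that there it is conjugate to $N'$ modulo every $z^n$. In particular, at $s=0$ we have $N^2=0$, and the generic rank of $N(z)$ equals the rank of $C$.

Multiplying $b'$ by the inverse of $G|_{z=0}$ does not change $R'$. So we may assume $G=1+zB+\cdots$. Then
\[
\tr(R\,s\partial_sU)=\tr(R's\partial_sU)-\tr(BC),\qquad\text{and}\qquad E=[B,C]\ \text{ at } s=0 .
\]
Thus $\eta_b(s\partial_s)$ is holomorphic. By \eqref{model}, it remains to prove that $\tr(\mu E)=-\tr(BC)$ at $s=0$.

\emph{Step 4: the trace identity.} Set $s=0$. By the degree bound in \eqref{ode}, $N$ is a map $\bigoplus\mathcal O(-k_a-1)\to\bigoplus\mathcal O(-k_a)$ of bundles on the projective $z$-line. Its image splits as $\bigoplus\mathcal O(-l_i)$. So $N=\alpha\delta$ for polynomial matrices $\alpha=\alpha_0+z\alpha_1+\cdots$ and $\delta=\delta_0+z\delta_1+\cdots$ with
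\[
\deg\alpha_{ai}\le l_i-k_a,\qquad\deg\delta_{ia}\le k_a+1-l_i .
\]
From $N^2=0$ we get $\delta\alpha=0$. From the equality of ranks, $\delta_0$ is surjective. Multiplying
\[
\alpha_1\delta_0+\alpha_0\delta_1=E=B\alpha_0\delta_0-\alpha_0\delta_0B
\]
on the left by $\delta_0$ gives $\delta_0\alpha_1=\delta_0B\alpha_0$. Hence $\tr(BC)=\tr(\delta_0\alpha_1)$.

By the degree bounds, only indices $a$ with $k_a=l_i-1$ contribute to $(\delta_0\alpha_1)_{ii}$, and only those with $k_a=l_i$ contribute to $(\delta_1\alpha_0)_{ii}$. Since $\delta_1\alpha_0=-\delta_0\alpha_1$, we conclude that
\[
\tr(\mu E)=\sum_i\Big((l_i-2)(\delta_0\alpha_1)_{ii}+(l_i-1)(\delta_1\alpha_0)_{ii}\Big)=-\tr(\delta_0\alpha_1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Put $\mathbf n=\cD_h^{2\kappa_h}\mathbf s$. On the disc above, $\cD_h$ vanishes to order $2r$. By Proposition \ref{residue}, $\mathbf n$ generates the canonical extension on this disc and on all nearby parallel discs. It therefore does so on the double cover of a neighborhood of $\Omega_0$.

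In particular, the monodromy of $\mathbf n$ around each component of $\mathcal N_0$ is $\pm1$. Since $\fH_h$ is simply connected, $\mathbf n^2$ is single valued. By Proposition \ref{cont}, a power of $\mathbf n$ is modular up to a character of $Sp_{2h}(\Z)$, and all such characters have finite order. So $\mathbf n$ is a modular frame. The formula for $F_1$ is the logarithm of $\mathbf n=\cD_h^{2\kappa_h}e^{2F_1}\mathbf e$.
\end{proof}

\section{The Case of the Banana Fourfold}

Let $h=3$. Near the cusp, $A$ is the Jacobian of a plane quartic $C$ and $\Theta\cong\mathrm{Sym}^2C$. The group $H_2(\Theta,\Z)$ is free of rank $16$, so its kernel in $H_2(A)$ has rank one, and $H^3(A,\Theta)$ has dimension $15$.

For $p\in C$, consider the curves $C_p=p+C$ and $C_p^-=K_C-p-C$ in $\Theta$. Their sum is a canonical divisor of $\Theta$. Each has self-intersection $1$ and canonical degree $3$. Hence $(C_p-C_p^-)^2=-2$, and the only classes of square $-2$ in the kernel are $\pm(C_p-C_p^-)$.

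On the enumerative side, $V$ is the toric surface attached to the edge from $0$ to $e_2+e_3$. The four alcoves around this edge fill an octahedron, whose pairs of opposite vertices are
\[
\{-e_1,\ e_1+e_2+e_3\},\qquad\{e_2,\ e_3\},\qquad\{0,\ e_2+e_3\}.
\]

\begin{proof}[Proof of Theorem \ref{TC}]
Let $\zeta_1,\zeta_2,\zeta_3$ be suitable translates of $w_1+\frac12(w_2+w_3)$, $\frac12(w_2-w_3)$ and $\frac12(w_2+w_3)$. Then $dw=\pm2\,d\zeta$, and $\theta$ is a monomial times
\[
\sqrt{Q_{01}}\cosh\zeta_1+\sqrt{Q_{23}}\cosh\zeta_2+\cosh\zeta_3+\cdots .
\]
Each omitted term is divisible by one of the other four variables $Q_{ij}$. Set those four to zero, and take $Q_{01},Q_{23}$ small and positive. With $\zeta_1,\zeta_2$ real and $\zeta_3=\ii(\pi+\varphi)$, $|\varphi|<\pi/2$, consider the convex body
\[
\Gamma_0=\big\{\sqrt{Q_{01}}\cosh\zeta_1+\sqrt{Q_{23}}\cosh\zeta_2\le\cos\varphi\big\}.
\]
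Its boundary is a totally real sphere in the smooth locus of the hypersurface, so it has self-intersection $-2$.

When the other four variables are small and nonzero, $\Gamma_0$ deforms to a relative cycle of $(A,\Theta)$, whose period is holomorphic in those variables at zero. Its boundary lies in the kernel above and has square $-2$. So it is homologous in $\Theta$ to $\pm(C_p-C_p^-)$. Adding a chain in $\Theta$ gives the chain $\Gamma$, and does not change the integral of $dw$.

Put $L_1=\log(2\cos\varphi)-\frac12\log Q_{01}$ and $L_2=\log(2\cos\varphi)-\frac12\log Q_{23}$. Let $Q_{01}$ and $Q_{23}$ tend to zero as powers of one parameter. The slice of $\Gamma_0$ at $\varphi$ then has area $4(L_1L_2-\pi^2/6)$, up to an error whose integral tends to zero. Over $|\varphi|<\pi/2$, the integral of $\log(2\cos\varphi)$ is $0$ and that of its square is $\pi^3/12$. Hence, with a suitable orientation,
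\begin{equation}\label{asym}
\frac1{2\pi\ii}\int_{\Gamma_0}dw=\log Q_{01}\log Q_{23}-\frac{\pi^2}3+o(1).
\end{equation}

By Theorem \ref{T0} and \eqref{qde}, the space of periods of $dw$ consists of the functions
\[
\int_Ze^D\,\bS1\big|_{z=1},\qquad D=\sum_m(\log c_m)D_m,\quad Z\in H_*(\tX)_\Lambda .
\]
Each is a polynomial in the $\log Q_{ij}$ with power series coefficients. Setting $Q=0$ in the coefficients gives its \emph{polynomial part}.

The absolute periods span the $14$-dimensional space of minors of $\Omega$. By \eqref{asym}, the polynomial part of the period over $\Gamma$ is a multiple of $\tau_{01}\tau_{23}+\frac1{12}$. This is not a combination of minors, because minors are affine along every rank one direction and $\tau_{01}\tau_{23}$ is not. The space of periods has dimension at most $15$, so a period is determined by its polynomial part.

For $Z=V$, the string equation and a dimension count give the period
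\[
\log Q_{01}\log Q_{23}+\sum_{\beta\ne0}\big\langle[V]\big\rangle_{0,\beta}Q^\beta .
\]
Constants are periods. Comparing with \eqref{asym} and dividing by $(2\pi\ii)^2$ proves the theorem.
\end{proof}

\begin{rmk}
When only $Q_{01}$ and $Q_{23}$ are nonzero, \eqref{Ifun} gives
\[
\sum_{\beta\ne0}\big\langle[V]\big\rangle_{0,\beta}Q^\beta=2\sum_{a+b>0}\frac{(a+b-1)!^2}{a!^2\,b!^2}\,Q_{01}^aQ_{23}^b .
\]
The body $\Gamma_0$ collapses at $(Q_{01},Q_{23})=(1,0)$, so the period should vanish there. This is Euler's identity $2\sum a^{-2}=\pi^2/3$, which checks the constant $\frac1{12}$.
\end{rmk}

\end{document}
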